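\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defn}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\alg}{{\bf g}}
\newcommand{\alw}{{\bf w}}
\newcommand{\alz}{{\bf z}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}

\title{Weak type estimates for heat semigroups on Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every sub-Laplacian on every connected Lie group, the heat maximal
operator, the variation operators, the Littlewood--Paley--Stein
functions and the multipliers of Laplace transform type are of weak type
$(1,1)$. The main ingredient is a scale invariant H\"older estimate for
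the heat kernel in $L^1$, which holds exactly on amenable groups.
\end{abstract}

\section{Abstract weak type theory}

\begin{defn}
Let $G$ be a connected Lie group, let $X_1,\dots,X_q$ be right-invariant
vector fields which generate its Lie algebra $\alg$, and let $\mu$ be a
left Haar measure multiplied by a positive character $\chi$. Put
$\nabla=(X_1,\dots,X_q)$. The \emph{sub-Laplacian} $L$ is the self-adjoint
operator on $L^2(\mu)$ with quadratic form $\int|\nabla f|^2d\mu$. It
\emph{has no drift} if $\chi=1$; then $L=-\sum X_j^2$.

Put $P_t=e^{-tL}$, and define probability measures $h_t$ by
$P_tf(x)=\int f(yx)\,dh_t(y)$. Let $|x|$ be the control distance from $x$
to $e$, let $\norm{\cdot}$ be the total variation norm, and put
$$
k_t=\partial_th_t,\qquad D_t(y)=\norm{h_t*\delta_y-h_t}.
$$
We call $L$ \emph{regular} if there are $C$ and $\alpha\in(0,1]$ such
that for all $t>0$ and $y\in G$
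\begin{itemize}
\item[\rm(R1)] $\int|x|^4dh_t(x)\leq Ct^2$,
\item[\rm(R2)] $D_t(y)\leq C(|y|/\sqrt t)^{\alpha}$,
\item[\rm(R3)] $\norm{k_t}\leq C/t$.
\end{itemize}
\end{defn}

Condition (R3) means that $P_t$ is a bounded holomorphic semigroup on
$L^1$.

\begin{theo}\label{main}
For every connected Lie group $G$ and every sub-Laplacian $L$ on $G$ the
following operators are of weak type $(1,1)$:
\begin{itemize}
\item the maximal operator $P^*f=\sup_{t>0}|P_tf|$,
\item for $r>2$, the variation
$V_rf=\sup_{0<t_0<t_1<\dots}(\sum_j|P_{t_{j+1}}f-P_{t_j}f|^r)^{1/r}$,
\item the square functions
$$
{\cal G}_1f=\Big(\int_0^\infty t|LP_tf|^2dt\Big)^{1/2},\qquad
{\cal G}_2f=\Big(\int_0^\infty|\nabla P_tf|^2dt\Big)^{1/2},
$$
\item the multipliers $\int_0^\infty a(t)LP_t\,dt$ with $a\in L^\infty$,
in particular $L^{is}$ for real $s$.
\end{itemize}
\end{theo}

\begin{theo}\label{regular}
Assume that $L$ has no drift. If $G$ is amenable, then $L$ is regular. If
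$G$ is not amenable, then each of {\rm(R1)}, {\rm(R2)}, {\rm(R3)} fails.
\end{theo}

{\bf Remark} Theorem \ref{main} gives the endpoint $p=1$ of Stein's
theory \cite{St} on Lie groups. For general symmetric Markov operators
there is no such endpoint \cite{O}. Cowling, Gaudry, Giulini and Mauceri
\cite{CGGM} proved the weak type of $P^*$ for groups of polynomial growth
and for several families of Iwasawa $AN$ groups. It is also known for
symmetric spaces \cite{A}, for Damek--Ricci spaces \cite{ADY} and for the
distinguished Laplacian on all Iwasawa groups \cite{AJ}. For
distinguished sub-Laplacians on $N\rtimes\R$, with $N$ stratified,
\cite{HS} and \cite{MOV} contain (R2) with $\alpha=1$ and multiplier
theorems of Mihlin--H\"ormander type. All these results depend on a
special form of $G$, and in exponential growth also of $L$. On a general
solvable group some holomorphy of the multiplier is necessary \cite{CM}.
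The qualitative statement $D_t(y)\to0$ for amenable $G$ is the Liouville
property, see \cite{Ra}. The recent weak type theorem for Riesz
transforms on complete manifolds \cite{CJLL}, based on the obstacle
decomposition of \cite{OSS}, does not cover the operators above.

\medskip
We use the metric $d(x,y)=|xy^{-1}|$, and we write $\gamma_t$ for the
Brownian motion on $G$. Thus $\gamma_0=e$, and $\gamma_t\gamma_s^{-1}$ has
law $h_{t-s}$ and is independent of the past. By symmetry
$(P_tf)\mu=h_t*(f\mu)$. Note that $D_t(y)$ and $\norm{k_t}$ do not
increase with $t$, and that
$$
\norm{h_t*\delta_x-h_t*\delta_z}=D_t(xz^{-1}),\quad
k_{t+s}=k_t*h_s=h_s*k_t,\quad k_t'=k_{t/2}*k_{t/2}.
$$

The following facts are standard. Balls of bounded radius are doubling.
If $p_t$ is the kernel of $P_t$, then for $0<t\leq T<\infty$ the local
Harnack inequality and the Gaussian bound \cite{VSC} give
\begin{equation}\label{local}
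t|\partial_tp_t(x,y)|+\sqrt t\,|\nabla_yp_t(x,y)|\leq C_Tp_{2t}(x,y),
\qquad\int|x|^4dh_t\leq C_Tt^2.
\end{equation}
So (R1)--(R3) always hold for $t\leq T$, with $\alpha=1$. A drift changes
nothing here, because with $c_j=X_j\chi(e)$
\begin{equation}\label{drift}
\chi^{1/2}L\chi^{-1/2}=-\sum X_j^2+{\textstyle\frac14}\sum c_j^2.
\end{equation}
If $G$ has polynomial growth and there is no drift, then (R1) and (R2)
hold for all $t$, by the Gaussian bounds for $p_t$ and $\nabla p_t$
\cite{SC}. We also need the main theorem of Hebisch \cite{H}.

\begin{theo}[Hebisch]\label{cz}
Let $G$ be amenable and $\chi=1$. There is $C$ such that for $f\in L^1$
and $\lambda>C\norm{f}_1/\mu(G)$ one can write $f=g+\sum f_i$, where
$|g|\leq C\lambda$, $\sum\norm{f_i}_1\leq C\norm{f}_1$, each $f_i$ has
integral zero and vanishes outside a set $Q_i\subset B(x_i,Cr_i)$, and the
$r_i$-neighbourhoods $Q_i^*$ of $Q_i$ satisfy
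$\sum\mu(Q_i^*)\leq C\norm{f}_1/\lambda$.
\end{theo}

First we show that regularity follows from a qualitative property. We say
that {\rm(U)} {\it holds on a set} $Z\subset G$ if for every $\eps>0$ there
are $\eta>0$ and $t_0$ such that
$$
D_t(y)\leq\eps\qquad\hbox{for }t\geq t_0,\ y\in Z,\ |y|\leq\eta\sqrt t.
$$

\begin{lem}\label{boot}
If {\rm(R1)} holds and {\rm(U)} holds on $G$, then $L$ is regular.
\end{lem}

{\it Proof}: By (\ref{local}), $D_t(y)\leq C|y|/\sqrt{\min(t,1)}$. After
decreasing $\eta$ we may therefore assume that $t_0=0$ and $\eta\leq1$.
Put $\omega_t(x)=1+|x|/\sqrt t$ and $N_t(\sigma)=\int\omega_t\,d|\sigma|$.
By (R1) and the Cauchy--Schwarz inequality
\begin{equation}\label{cs}
N_t(h_t*\delta_z-h_t)\leq C_1\omega_t(z)D_t(z)^{1/2}.
\end{equation}
Choose $\eps$ with $4C_1\sqrt\eps\leq1$, the corresponding $\eta$, and
$M\geq4$ with $4C_1(1+1/\eta)\leq\sqrt{M-1}$. Let $t=(M-1)s$. If
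$|z|\leq\eta\sqrt t$, the right side of (\ref{cs}) is at most $1/2$.
Otherwise it is at most
$2C_1(1+1/\eta)|z|/\sqrt t\leq|z|/(2\sqrt s)$. In both cases it is at most
$\omega_s(z)/2$. If $\sigma(G)=0$, then
$h_t*\sigma=\int(h_t*\delta_z-h_t)\,d\sigma(z)$, so
$$
N_{Ms}(h_{(M-1)s}*\sigma)\leq N_s(\sigma)/2.
$$
We iterate, starting from $s=|y|^2$ and $\sigma=h_s*\delta_y-h_s$, for
which $N_s(\sigma)\leq C$. This gives $D_{M^n|y|^2}(y)\leq C2^{-n}$, hence
(R2) with $M^{\alpha/2}=2$.

From (R1) and (R2) we get
$$
\norm{h_{t+u}-h_t}\leq\int D_t(y)\,dh_u(y)\leq C(u/t)^{\alpha/2}.
$$
We deduce (R3) by an argument in the spirit of Kato's criterion \cite{K}.
The number $\kappa=\sup_{t\leq T}t\norm{k_t}$ is finite for each finite
$T$. For $t\leq T$ and $u=\tau t$ write
$$
uk_t=h_{t+u}-h_t-\int_0^uk_{t/2}*(h_{t/2+v}-h_{t/2})\,dv.
$$
It follows that $t\norm{k_t}\leq2/\tau+2C(2\tau)^{\alpha/2}\kappa$. For a
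small $\tau$ independent of $T$ the last term is at most $\kappa/2$, so
$\kappa\leq4/\tau$.
$\diamond$

\medskip
We call a sublinear operator $A$ {\it admissible} if it is bounded on
$L^2$ and, for $f\in L^2$,
$$
|Af|\leq C(|f|+Sf),\qquad\hbox{where}\quad
Sf=\int_0^\infty|LP_tf|\,dt+{\cal G}_1f.
$$

\begin{lem}\label{list}
If all admissible operators are of weak type $(1,1)$ on $L^1\cap L^2$,
then the conclusion of \ref{main} holds.
\end{lem}

{\it Proof}: The operators $P^*$ and $V_r$ are bounded on $L^2$ by
\cite{St} and \cite{LX}. The multipliers and ${\cal G}_1$ are bounded on
$L^2$ by the spectral theorem. Since $\partial_tP_tf=-LP_tf$, all of them
are admissible.

For ${\cal G}_2$ we use Stein's convexity argument together with a
truncation. It is enough to consider $f\geq0$ in $L^1\cap L^2$. Take
$\psi\in C^2$ with $\psi(0)=\psi'(0)=0$, $0\leq\psi''\leq1$, $\psi''=1$ on
$[0,\lambda]$ and $\psi''=0$ on $[2\lambda,\infty)$. Then
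$\partial_t\int\psi(P_tf)\,d\mu=-\int\psi''(P_tf)|\nabla P_tf|^2d\mu$, so
$$
\int_{\{P^*f\leq\lambda\}}({\cal G}_2f)^2d\mu\leq\int\psi(f)\,d\mu
\leq2\lambda\norm{f}_1.
$$
Hence
$\mu\{{\cal G}_2f>\lambda\}\leq\mu\{P^*f>\lambda\}+2\norm{f}_1/\lambda$.
All estimates extend to $L^1$: for the multipliers by density, for the
other operators by Fatou's lemma.
$\diamond$

\medskip
Put
$$
S_Tf=\int_0^T(|LP_tf|+t|L^2P_tf|)\,dt,\quad
Uf=\int_4^\infty(t^{1/4}|LP_tf|+t^{3/4}|L^2P_tf|)\,dt.
$$
For an interval $I$ we have
$\norm{F}_{L^2(I)}\leq|I|^{-1/2}\int_I|F|+|I|^{1/2}\int_I|F'|$. Applying
this to $F(t)=LP_tf(x)$ on the intervals $[2^j,2^{j+1}]$ and
$[n^2,(n+1)^2]$ we obtain
\begin{equation}\label{dom}
Sf\leq CS_\infty f,\qquad Sf\leq C(S_4f+Uf).
\end{equation}

\begin{lem}\label{horm}
Let $T=4$, or let $T=\infty$ and $L$ be regular. Assume that $f\in L^1$
vanishes outside $Q\subset B(x_0,C_0r)$, and let $Q^*$ be the
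$r$-neighbourhood of $Q$. If $\int f\,d\mu=0$, or if $T=4$ and $r\geq1/5$,
then
$$
\int_{G\setminus Q^*}S_Tf\,d\mu\leq C\norm{f}_1,
$$
with $C$ depending only on $L$ and $C_0$.
\end{lem}

{\it Proof}: Conditions (R1)--(R3) hold for $t\leq2T$. Let $t\leq T$ and
$E_r=\{|x|\geq r\}$. If $t\leq r^2$, Taylor's formula with the step
$u=t^2/r^2\leq t$ gives
$$
|k_t|(E_r)\leq u^{-1}(h_t+h_{t+u})(E_r)+u\norm{k_{t/2}}^2\leq Cr^{-2}.
$$
For $t>r^2$ the same bound follows from (R3). Consequently
$$
t|k_t'|(E_r)\leq2t\norm{k_{t/2}}\,|k_{t/2}|(E_{r/2})\leq Cr^{-2}.
$$
If $z\in Q$ and $xz\notin Q^*$, then $x\in E_r$. So the times $t\leq r^2$
contribute at most $C\norm{f}_1$.

Now let $t>r^2$ and $\int f\,d\mu=0$. Then
$\norm{P_{t/2}f}_1\leq\norm{f}_1\sup_{z\in Q}D_{t/2}(zx_0^{-1})$, hence
$$
\norm{LP_tf}_1+t\norm{L^2P_tf}_1\leq Ct^{-1}\norm{P_{t/2}f}_1
\leq Ct^{-1}(r/\sqrt t)^\alpha\norm{f}_1.
$$
The integral of this over $t>r^2$ is at most $C\norm{f}_1$. In the
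remaining case $1/25\leq t\leq4$, and (R3) suffices.
$\diamond$

\begin{theo}\label{abstr}
If $G$ is amenable and $L$ is regular and has no drift, then every
admissible operator $A$ is of weak type $(1,1)$.
\end{theo}

{\it Proof}: Let $f\in L^1\cap L^2$. For $\lambda\leq C\norm{f}_1/\mu(G)$
the estimate is trivial. Otherwise decompose $f$ as in \ref{cz}. Then
$\norm{g}_2^2\leq C\lambda\norm{f}_1$, and by (\ref{dom})
$$
|Af|\leq|Ag|+C\sum(|f_i|+S_\infty f_i).
$$
Therefore
$$
\mu\{|Af|>\lambda\}\leq\frac{4\norm{Ag}_2^2}{\lambda^2}+\sum\mu(Q_i^*)
+\frac C\lambda\sum\int_{G\setminus Q_i^*}S_\infty f_i\,d\mu,
$$
which by \ref{horm} is at most $C\norm{f}_1/\lambda$.
$\diamond$

\section{Base case}

Here we establish (U) on a suitable normal subgroup. In this section and
in the next one $L$ has no drift.

\begin{theo}\label{base}
Let $G$ be simply connected, amenable, and not of polynomial growth. Then
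$\alg$ has a nonzero abelian ideal $\alz$ such that {\rm(U)} holds on
$Z=\exp\alz$ and, for $v\in\alz$,
\begin{equation}\label{dist}
|\exp v|\leq C\log(2+\norm{v}),\qquad\norm{v}\leq Ce^{C|\exp v|}.
\end{equation}
\end{theo}

Two lemmas precede the proof. Minimal ideals similar to the one below
appear in the work of Ludwig and M\"uller \cite{LM}.

\begin{lem}\label{ideal}
There are an abelian ideal $V=V_1\oplus V_0$ of $\alg$ with $V_1\ne0$, a
subspace $\alw\subset\alg$, a homomorphism $\phi:G\to\R$ and an element
$H\in\alg$ with $d\phi(H)=1$ such that:
\begin{itemize}
\item $V_0$ is an ideal, and $b(x)=\Ad(x)|_{V_0}$ satisfies
$\norm{b(x)}\leq C(1+|x|)^C$,
\item the action $a(x)$ of $x$ on $V/V_0\cong V_1$ is $e^{\phi(x)}$ times an
orthogonal map, for some scalar product on $V_1$,
\item $[H,V_1]\subset V_1$, $d\phi(\alw)=0$, $[\alw,V_0]=0$, and
$[\alw,V_1]$ spans $V_0$.
\end{itemize}
\end{lem}

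{\it Proof}: We have $G=KR$, where $K$ is compact and $R$ is the radical,
with Lie algebra ${\bf r}$. In an irreducible real representation of $G$
the ideal $[\alg,{\bf r}]$ acts trivially, by Lie's theorem. So $R$ maps
into the commutant, which is a division algebra. Hence in such a
representation $x$ acts as $e^{\phi(x)}$ times an orthogonal map, for a
homomorphism $\phi$ which we call the weight. If all composition factors
of $\Ad$ had weight zero, $G$ would have polynomial growth
\cite{Gu}, \cite{J}.

Let $V$ be minimal among the ideals which have a composition factor of
nonzero weight, and let $V_0$ be a maximal proper submodule of $V$. All
factors of $V_0$ have weight zero, and $V/V_0$ is irreducible with a
weight $\phi\ne0$. The matrices $b(x)$ are block triangular with
orthogonal diagonal blocks. Writing $x$ as a product of at most $|x|+1$
elements of length at most $1$ we get the bound for $b(x)$.

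Choose $H$ with $d\phi(H)=1$. Let $\alg_s$ be the real subspace which
corresponds to the eigenvalues of $\ad(H)$ with real part $s$. Then
$[\alg_s,\alg_{s'}]\subset\alg_{s+s'}$, $V_0=V\cap\alg_0$, and
$V=V_1\oplus V_0$ with $V_1=V\cap\alg_1$. Put $\alw=\alg_{-1}$. Since
$\alw=[H,\alw]$, we have $d\phi(\alw)=0$. Comparing real parts we see that
$$
[\alg_s,V_0]=0\quad(s\ne0),\qquad[\alg_s,V_1]=0\quad(s\ne0,-1).
$$
It follows that $V_1$ and $[\alw,V_1]$ span an ideal, which by minimality
is $V$. So $[\alw,V_1]$ spans $V_0$. The same relations give $[V_1,V]=0$.
Finally $V_0$ commutes with $\alw$ and with $V_1$, hence with itself.
$\diamond$

\medskip
We extend the scalar product to $V$ so that $V_1\perp V_0$, and we fix a
scalar product on $\alw$. Since $G$ is simply connected, $\exp$ maps $V$
isomorphically onto a closed normal subgroup. The next lemma is an
instance of exponential distortion, compare \cite{Os} and
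\cite[Section 3]{H}.

\begin{lem}\label{distl}
The estimates {\rm(\ref{dist})} hold for all $v\in V$.
\end{lem}

{\it Proof}: For $v\in V_1$ and $s=\log(2+\norm{v})$ we have
$$
\exp v=\exp(sH)\exp(e^{-s\,\ad H}v)\exp(-sH),\qquad
\norm{e^{-s\,\ad H}v}\leq1.
$$
A vector $v\in V_0$ can be written as $\sum[W_l,v_l]$, where $W_l$ is a
fixed basis of $\alw$, $v_l\in V_1$ and $\norm{v_l}\leq C\norm{v}$. Moreover
$\exp[W_l,v_l]$ is the commutator of $\exp W_l$ and $\exp v_l$. This proves
the first estimate.

By Ado's theorem $\alg$ has a faithful representation $\rho$ in which the
nilradical, and so $V$, acts by nilpotent matrices. It integrates to $G$,
and $\norm{\rho(x)}\leq Ce^{C|x|}$. As $\rho(v)$ is a fixed polynomial in
$\rho(\exp v)$, the second estimate follows.
$\diamond$

\medskip
{\it Proof of \ref{base}}: We take $\alz=V$ if $V_0=0$, and $\alz=V_0$
otherwise. Only (U) remains to be proved. Fix $\eps\in(0,1)$ and put
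$m=\dim V_0$. The parameters will be chosen in this order: an integer $n$,
then $\sigma>0$, then a large time $s$. Our aim is to estimate $D_{ns}$.

Let $y_1,y_2,\dots$ be independent with law $h_s$. The process
$\phi(\gamma_t)$ is a real Brownian motion. It is nondegenerate, because
the $X_j$ generate $\alg$. So $s^{-1/2}\phi(y_i\cdots y_1)$ is a centred
Gaussian random walk whose law does not depend on $s$. Such a walk is
unbounded in both directions. Hence there is $n$ such that with
probability at least $1-\eps$ we can find indices
$1\leq i_0<l_1<i_1<\dots<l_m<i_m\leq n$ with
\begin{equation}\label{swing}
\phi(y_{i_j}\cdots y_1)\leq-\sqrt s,\qquad\phi(y_{l_j}\cdots y_1)\geq0
\qquad\hbox{for all }j.
\end{equation}
We choose them as functions of $y_1,\dots,y_n$.

Next we insert noise between the $y_i$. Let $v_i\in V$ and $W_i\in\alw$ be
centred Gaussian vectors with covariance $\sigma^2I$, independent of each
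other and of the $y_i$. Put
$$
x=\exp(v_n)\exp(W_n)y_n\cdots\exp(v_1)\exp(W_1)y_1.
$$
For $s\geq1$ we have
$\norm{\delta_u*h_s-h_s}\leq\norm{\delta_u*h_1-h_1}$, and the right side
tends to $0$ as $u\to e$. So we can choose $\sigma$, independent of $s$,
for which the law of $x$ is within $\eps$ of $h_{ns}$.

Put $x_0=e$ and $x_i=\exp(W_i)y_ix_{i-1}$. Since $V$ is an abelian ideal,
\begin{equation}\label{lin}
x=x_n\exp\Big(\sum_{i=1}^n\Ad(x_i^{-1})v_i\Big).
\end{equation}
We claim that for large $s$, with probability at least $1-3\eps$, every
$z\in\alz$ can be written as
\begin{equation}\label{repr}
z=\sum_{i=1}^n\Ad(x_i^{-1})z_i,\qquad z_i\in V,\qquad
\sum_i\norm{z_i}\leq e^{-\sqrt s/2}\norm{z}.
\end{equation}

The claim implies (U). Indeed, condition on all $y_i$ and $W_i$, and assume
(\ref{repr}). By (\ref{lin}), replacing $x$ by $x\exp z$ amounts to
replacing each $v_i$ by $v_i+z_i$. This changes the joint law of the $v_i$
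by at most $\sum\norm{z_i}/\sigma$ in total variation. Therefore
$$
D_{ns}(\exp z)\leq2\eps+6\eps+\sigma^{-1}e^{-\sqrt s/2}\norm{z}.
$$
If $|\exp z|\leq\eta\sqrt{ns}$ with $\eta$ small, then (\ref{dist}) gives
$\norm{z}\leq e^{\sqrt s/3}$ for large $s$. So $D_{ns}(\exp z)\leq9\eps$ for
large $s$.

We now prove the claim. We have $a(\exp W)=I$ and $b(\exp W)=I$ for
$W\in\alw$, so $a_i=a(x_i)$ and $b_i=b(x_i)$ depend only on
$y_1,\dots,y_i$. By (\ref{swing}),
\begin{equation}\label{low}
\norm{a_{i_j}u}\leq e^{-\sqrt s}\norm{u},\qquad u\in V_1.
\end{equation}
If $V_0=0$, we take $z_{i_0}=a_{i_0}z$ and $z_i=0$ for $i\ne i_0$, and we
are done.

Let $V_0\ne0$. Now no single $\Ad(x_i^{-1})$ expands $\alz$ exponentially,
and we have to combine different times. Define $\Gamma(x):V_1\to V_0$ by
$$
\Ad(x^{-1})a(x)u=u+\Gamma(x)u.
$$
A direct computation gives
$$
\Gamma(yx)=\Gamma(x)+b(x)^{-1}\Gamma(y)a(x),\qquad
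\Gamma(\exp W)u=-[W,u].
$$
Hence
\begin{equation}\label{incr}
(\Gamma(x_i)-\Gamma(x_{i-1}))u
=b_{i-1}^{-1}\Gamma(y_i)a_{i-1}u-b_i^{-1}[W_i,a_iu].
\end{equation}
Take auxiliary standard Gaussian vectors $u_1,\dots,u_m\in V_1$,
independent of each other and of everything else, and put
\begin{equation}\label{wj}
\begin{split}
w_j&=(\Gamma(x_{i_j})-\Gamma(x_{i_{j-1}}))u_j\\
&=\Ad(x_{i_j}^{-1})a_{i_j}u_j-\Ad(x_{i_{j-1}}^{-1})a_{i_{j-1}}u_j.
\end{split}
\end{equation}
By the first expression $w_j\in V_0$. By the second one and (\ref{low}),
$w_j$ has a representation as in (\ref{repr}) with
$\sum\norm{z_i}\leq2e^{-\sqrt s}\norm{u_j}$. We will show that the $w_j$
form a basis of $V_0$ with a controlled dual basis. As in \cite{SST}, we
estimate the distance from each vector to the span of the others.

Condition on the $y_i$, and put $B=\max_{i\leq n}\norm{b_i}$. By
(\ref{incr}), $w_j$ depends only on $u_j$ and on the $W_i$ with
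$i_{j-1}<i\leq i_j$. So the $w_j$ are independent.

Fix $j$ and a unit vector $\xi\in V_0$. Write $l=l_j$ and
$\xi'=(b_l^{-1})^*\xi$, so that $\norm{\xi'}\geq1/B$. Since $[\alw,V_1]$
spans $V_0$, there is a unit vector $W\in\alw$ for which the functional
$u\mapsto\langle\xi',[W,u]\rangle$ has norm at least $c/B$. Here $c>0$
depends only on $\alg$. By (\ref{swing}), $a_l$ is an orthogonal map
multiplied by a number which is at least $1$. Hence, for $\tau>0$,
$$
|\langle\xi',[W,a_lu_j]\rangle|\geq c\tau/B
$$
with probability at least $1-\tau$. Suppose that this holds, and condition
on everything except $W_l$. By (\ref{incr}), $\langle\xi,w_j\rangle$ is then
Gaussian with standard deviation at least $c\sigma\tau/B$. Altogether
\begin{equation}\label{small}
{\mathbb P}\big(|\langle\xi,w_j\rangle|<c\sigma\tau^2/B\big)\leq2\tau.
\end{equation}

Let $\xi_j$ be a unit vector orthogonal to all $w_k$ with $k\ne j$, chosen
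as a measurable function of these vectors. It is independent of $w_j$, so
(\ref{small}) applies with $\xi=\xi_j$. Take $\tau=\eps/(2m)$. With
probability at least $1-\eps$ we have
$|\langle\xi_j,w_j\rangle|\geq c\sigma\tau^2/B$ for all $j$. Then the $w_j$
form a basis of $V_0$, and every $z\in V_0$ equals $\sum\beta_jw_j$ with
$$
|\beta_j|=\frac{|\langle\xi_j,z\rangle|}{|\langle\xi_j,w_j\rangle|}
\leq\frac{B\norm{z}}{c\sigma\tau^2}.
$$
Finally, $\E|y_i|\leq Cs$ by the triangle inequality. So for large $s$,
with probability at least $1-\eps$, we have $|y_i|\leq s^2$ and
$\norm{u_j}\leq s$ for all $i\leq n$ and $j\leq m$. Then $B\leq s^C$ by
\ref{ideal}, and (\ref{wj}) gives a representation of $z$ with
$$
\sum\norm{z_i}\leq\frac{2ms^{C+1}}{c\sigma\tau^2}\,e^{-\sqrt s}\norm{z}.
$$
This proves (\ref{repr}) for large $s$. The existence of such
representations does not involve the auxiliary $u_j$, so the claim follows.
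$\diamond$

\section{Reduction to the base case}

We prove the first part of \ref{regular}. By \ref{boot} it is enough to
show that on an amenable group $G$ both (R1) and (U) hold.

\medskip
{\bf Step} 1. Let $x\mapsto\bar x$ be the map onto a quotient group,
equipped with the images of the $X_j$. The image of $h_t$ is the heat
measure $\bar h_t$ of the quotient. Horizontal curves can be lifted, so
$|\bar x|$ is the least length of a preimage of $\bar x$. Thus (R1) and (U)
pass to quotients. The universal cover of $G$ is amenable, so we may assume
that $G$ is simply connected.

\medskip
{\bf Step} 2. We use induction on $\dim G$. For groups of polynomial growth
both properties are known. In the other case take $Z=\exp\alz$ from
\ref{base}. The group $G/Z$ is simply connected, amenable and of smaller
dimension, so it satisfies (R1) and (U). From now on the bar denotes
passage to $G/Z$.

\medskip
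{\bf Step} 3. We prove (R1) for $G$. For related bounds on polycyclic
groups see \cite{Th}. By (\ref{local}) and the triangle inequality we may
assume that $t=n$ is a positive integer. Put
$$
R=\max_{k\leq n}|\bar\gamma_k|,\qquad
\ell=\max_{1\leq k\leq n}|\gamma_k\gamma_{k-1}^{-1}|.
$$
Choose $y_k\in G$ with $\bar y_k=\bar\gamma_k$, $|y_k|\leq R$ and $y_0=e$.
The element $y_k^{-1}\gamma_k\gamma_{k-1}^{-1}y_{k-1}$ belongs to $Z$ and has
length at most $2R+\ell$. By (\ref{dist}) it equals $\exp v_k$ with
$\norm{v_k}\leq Ce^{C(R+\ell)}$. The product of these elements telescopes,
so $\gamma_n=y_n\exp(v_1+\dots+v_n)$. Using (\ref{dist}) again we get
$$
|\gamma_n|\leq C(1+\log n+R+\ell).
$$
Clearly $\E\ell^4\leq Cn$. Every interval $[0,k]$ is a union of dyadic
intervals of distinct lengths. There are at most $n2^{-j}$ dyadic
intervals of length $2^j$ in $[0,n]$. So (R1) for $G/Z$ gives
$$
(\E R^4)^{1/4}\leq C\sum_{2^j\leq n}(n2^{-j})^{1/4}2^{j/2}\leq C\sqrt n.
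$$
Hence $\E|\gamma_n|^4\leq Cn^2$.

\medskip
{\bf Step} 4. We prove (U) on $G$. Fix $\eps>0$. Let $\eta_1\leq1$ and
$\eta_2$ correspond to $\eps$ in (U) on $G/Z$ and on $Z$, respectively. Let
$s$ be large and $|y|\leq\eta_1\sqrt s$. The images of $h_s*\delta_y$ and
$h_s$ in $G/Z$ differ by at most $\eps$. Taking a maximal coupling of the
images and lifting it by disintegration, we get random elements $x$ and
$x'$ with laws $h_s*\delta_y$ and $h_s$ such that $xx'^{-1}\in Z$ with
probability at least $1-\eps$.

By Step 3, $\E|xx'^{-1}|\leq C\sqrt s$. So with probability at least
$1-2\eps$ the element $xx'^{-1}$ lies in $Z$ and has length at most
$C\sqrt s/\eps$. Put $M=(C/(\eps\eta_2))^2$. Then
$$
D_{(M+1)s}(y)\leq\E\norm{h_{Ms}*\delta_x-h_{Ms}*\delta_{x'}}
=\E D_{Ms}(xx'^{-1})\leq\eps+4\eps.
$$
This is (U) on $G$, with $5\eps$ in place of $\eps$ and
$\eta=\eta_1/\sqrt{M+1}$. The induction is complete.
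$\diamond$

\section{Groups with a spectral gap}

We say that $L$ has a {\it spectral gap} if $L\geq\theta$ for some
$\theta>0$. If $L$ has a drift, it has a spectral gap by (\ref{drift}). If
$G$ is not amenable and there is no drift, then $P_1$ is the image of $h_1$
under the regular representation, and its norm on $L^2$ is less than $1$
\cite{DG}. So again there is a spectral gap.

\begin{theo}\label{gap}
If $L$ has a spectral gap, then every admissible operator is of weak type
$(1,1)$.
\end{theo}

The first lemma is the classical truncation argument of potential theory.

\begin{lem}\label{green}
If $L\geq\theta>0$ and $0\leq f\in L^1\cap L^2$, then
$\mu\{L^{-1}f>\lambda\}\leq\norm{f}_1/(\theta\lambda)$.
\end{lem}

{\it Proof}: Put $u=L^{-1}f\geq0$ and $v=\min(u,\lambda)$. Then
$$
\theta\lambda^2\mu\{u>\lambda\}\leq\theta\norm{v}_2^2
\leq\int|\nabla v|^2d\mu=\int\nabla u\cdot\nabla v\,d\mu
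=\int fv\,d\mu\leq\lambda\norm{f}_1.
$$
$\diamond$

\begin{lem}\label{score}
For every sub-Laplacian and $t\geq2$
$$
|k_t|\leq Ct^{-2/5}h_{t+1}+e_t,\qquad|k_t'|\leq Ct^{-4/5}h_{t+2}+e_t,
$$
where $e_t$ are positive measures with $\norm{e_t}\leq C\exp(-ct^{1/5})$.
\end{lem}

{\it Proof}: By (\ref{local}), $k_1=\zeta h_2$ with a bounded function
$\zeta$, and $\int\zeta\,dh_2=0$. For each $i=1,\dots,n$ we have
$k_{2n-1}=h_2^{*(i-1)}*k_1*h_2^{*(n-i)}$. Let $y_1,\dots,y_n$ be independent
with law $h_2$. Averaging over $i$ we get
$$
k_{2n-1}=\E\Big(\frac1n\sum_{i=1}^n\zeta(y_i)\,\delta_{y_1\cdots y_n}\Big).
$$
By Hoeffding's inequality $|n^{-1}\sum\zeta(y_i)|\leq n^{-2/5}$ outside an
event of probability $2\exp(-cn^{1/5})$. This gives the first estimate for
$t=2n-1$. Convolution with $h_u$, $0<u<2$, extends it to all $t\geq1$. The
second estimate follows from $k_t'=k_{t/2}*k_{t/2}$.
$\diamond$

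\medskip
{\it Proof of \ref{gap}}: Since $1/4<2/5$ and $3/4<4/5$, Lemma \ref{score}
gives $Uf\leq CL^{-1}|f|+E|f|$ with an operator $E$ bounded on $L^1$. By
\ref{green}, $U$ is of weak type $(1,1)$.

The rest is local theory. Fix $f\in L^1\cap L^2$ and $\lambda>0$. Let $r(x)$
be the supremum of the radii $r\leq1$ for which the mean of $|f|$ over
$B(x,r)$ exceeds $\lambda$, and let $r(x)=0$ if there are none. By the
Vitali lemma there are disjoint balls $B_i=B(x_i,r_i)$ with
$r(x_i)/2<r_i\leq1$, on which the mean of $|f|$ exceeds $\lambda$, and such
that the balls $5B_i$ cover $\{r(x)>0\}$. Partition $\bigcup5B_i$ into sets
$Q_i$ with $B_i\subset Q_i\subset5B_i$.

If $r_i\leq1/5$, the mean of $|f|$ over $5B_i$ is at most $\lambda$. By
local doubling the mean $m_i$ of $f$ over $Q_i$ satisfies
$|m_i|\leq C\lambda$, and we put $f_i=(f-m_i)1_{Q_i}$. If $r_i>1/5$, we put
$f_i=f1_{Q_i}$. Let $g=f-\sum f_i$. By the Lebesgue differentiation theorem
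$|g|\leq C\lambda$. Also $\sum\norm{f_i}_1\leq2\norm{f}_1$ and
$\sum\mu(6B_i)\leq C\norm{f}_1/\lambda$. For admissible $A$, (\ref{dom})
gives
$$
|Af|\leq|Ag|+C\sum(|f_i|+S_4f_i)+CU(f-g).
$$
The first two terms are estimated as in \ref{abstr}, using \ref{horm} with
$T=4$. The last one is estimated by the weak type of $U$.
$\diamond$

\medskip
{\it Proof of \ref{main}}: If $G$ is amenable and there is no drift, we use
the first part of \ref{regular} and \ref{abstr}. In all other cases we use
\ref{gap}. Then \ref{list} ends the proof.
$\diamond$

\begin{cor}
The conclusion of \ref{main} holds for the Laplace--Beltrami operator of
every connected homogeneous Riemannian manifold.
\end{cor}

{\it Proof}: Write the manifold as $K\backslash G$, where $G$ is a connected
Lie group acting by isometries and $K$ is compact. Give $G$ a
right-invariant and left $K$-invariant metric for which the projection is a
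Riemannian submersion. Its volume is a right Haar measure, that is, a left
Haar measure multiplied by a character. So the Laplace--Beltrami operator
of $G$ is a sub-Laplacian in our sense. We apply \ref{main} to left
$K$-invariant functions.
$\diamond$

\begin{cor}
Let an amenable connected Lie group $G$ act measurably on a probability
space $(\Omega,\nu)$, preserving $\nu$, and let $L$ have no drift. Then for
every $f\in L^1(\Omega)$ the averages $\int f(y\omega)\,dh_t(y)$ converge for
almost every $\omega$ as $t\to\infty$.
\end{cor}

{\it Proof}: For $f\in L^2$ this is a theorem of Stein \cite{St}, so it is
enough to prove a weak type maximal inequality. We use Calder\'on's
transference. Put
$$
M_Rf(\omega)=\sup_{t\geq1}\int_{B(e,R)}|f(y\omega)|\,dh_t(y).
$$
By amenability there is a compact set $F$ of positive measure with
$\mu(F')\leq2\mu(F)$, where $F'=B(e,R)F$. Let
$f_\omega(x)=|f(x\omega)|1_{F'}(x)$. For $x\in F$ we have
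$M_Rf(x\omega)\leq P^*f_\omega(x)$. Hence
$$
\mu(F)\,\nu\{M_Rf>\lambda\}
\leq\int\mu\{P^*f_\omega>\lambda\}\,d\nu(\omega)
\leq\frac C\lambda\mu(F')\norm{f}_1,
$$
and we let $R\to\infty$.
$\diamond$

\section{Necessary condition for regularity}

It remains to prove the second part of \ref{regular}.

\begin{theo}
If $L$ has no drift and satisfies one of {\rm(R1)}, {\rm(R2)}, {\rm(R3)},
then $G$ is amenable.
\end{theo}

{\it Proof}: Condition (R2) says in particular that the absolutely
continuous measures $h_t$ are asymptotically invariant, uniformly on
compact sets. This is Reiter's criterion for amenability.

Suppose now that $G$ is not amenable, so that $L\geq\theta>0$. By Kingman's
subadditive theorem $|\gamma_n|/n$ converges almost surely to a constant
$v$. Volume growth is at most exponential, so
$$
h_n(B(e,r))\leq\mu(B(e,r))^{1/2}\norm{p_n(\cdot,e)}_2\leq Ce^{Cr-\theta n}.
$$
Hence $v>0$, which contradicts (R1). Moreover, for a fixed integer $N$ the
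measures $h_{Nn}$ and $h_{(N+1)n}$ concentrate, as $n\to\infty$, on disjoint
annuli. So $\norm{h_{(N+1)n}-h_{Nn}}\to2$. Under (R3) this norm would be at
most $C/N$, which is impossible for large $N$.
$\diamond$

\end{document}
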